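\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}

\begin{document}
\title{Finitely dependent processes that are not factors of Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\F$ be the free group of rank 2. We show that every countable group containing $\F\times\Z$ carries a finitely dependent process which is not a factor of any Bernoulli shift. If the group contains $\F\times\F\times\F$, the process can be chosen so that it is not even a weak limit of such factors.
\end{abstract}

\section{Introduction}
Which stationary processes can be manufactured equivariantly from independent random variables? One expects this to be possible whenever distant coordinates are close enough to being independent. Here we show that it can fail when they are exactly independent. We begin by fixing terminology.

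Let $G$ be a countable group and $A$ a finite set. The group acts on $A^G$ by $(gx)(h)=x(g^{-1}h)$, and a {\em process over $G$} is an invariant Borel probability measure $\mu$ on $A^G$. The process is {\em finitely dependent} if there is a finite set $D\subset G$ such that the restrictions $x|_U$ and $x|_V$ are independent whenever $UD\cap VD=\emptyset$.

Write $\Omega_G$ for the Bernoulli shift $[0,1]^G$, with the product of Lebesgue measures. A process is a {\em Bernoulli factor} if it is the law of a measurable equivariant map $\Omega_G\to A^G$. Every Bernoulli shift over $G$ is a factor of $\Omega_G$, so nothing would be gained by allowing other bases. A {\em weak limit} of processes is a limit in the weak* topology on measures on $A^G$. Throughout, $\F$ is the free group of rank 2.

We prove two theorems about these notions.
\begin{thm}\label{thm:main}
Suppose that $G$ contains one of the following:
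\begin{enumerate}
\item the group $\F\times\Z$;
\item a group $\Lambda\times\Z^2$ with $\Lambda$ nonamenable;
\item an infinite finitely presented group $H$ with property (T) and $H_2(H,\Z)\ne0$.
\end{enumerate}
Then some finitely dependent process over $G$ is not a Bernoulli factor.
\end{thm}

\begin{thm}\label{thm:limit}
If $G$ contains $\F\times\F\times\F$ then some finitely dependent process over $G$ is not a weak limit of Bernoulli factors.
\end{thm}

The basic examples are easy to describe. Let $T_d$ be the $d$-regular tree and let $P$ be a Cartesian product of regular trees (the line $\Z=T_2$ is allowed). A {\em signing} of $P$ assigns $\pm1$ to each edge. A square is {\em frustrated} if the product of its four signs is $-1$, and the signing is {\em fully frustrated} if every square is frustrated. A random signing is a {\em factor of i.i.d.} if it is a measurable $\mathrm{Aut}(P)$-equivariant function of i.i.d.\ labels on the vertices.

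\begin{thm}\label{thm:graph}
The uniformly random fully frustrated signing of $P$ is $\mathrm{Aut}(P)$-invariant, and its restrictions to two sets of edges with no common vertex are independent. If $P=T_d\times\Z$ with $d\ge3$, it is not a factor of i.i.d. If $P=T_d\times T_d\times T_d$ with $d$ sufficiently large, it is not a weak limit of factors of i.i.d.
\end{thm}

Here is the background. Any function of finitely many coordinates of a Bernoulli shift generates a finitely dependent process, called a block factor. Following work of Aaronson, Gilat, Keane and de Valk \cite{AGKV89}, Burton, Goulet and Meester \cite{BGM93} found a finitely dependent process over $\Z$ which is not a block factor. The finitely dependent colorings of Holroyd and Liggett \cite{HL16} are natural examples of the same kind.

These examples are nevertheless Bernoulli factors. Smorodinsky \cite{Sm92} proved that finitely dependent processes over $\Z$ are finitarily isomorphic to Bernoulli shifts, and Spinka \cite{Sp20} proved that on a transitive amenable graph every finitely dependent invariant process is a finitary factor of i.i.d. Lyons \cite{Ly17} asked whether finitely dependent processes on regular trees are factors of i.i.d., and Spinka \cite{Sp20} raised the question for nonamenable transitive graphs in general. The theorems above answer the general question negatively. We know of no earlier counterexample on any transitive graph or group.

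We do not settle the case of trees. However, the signings of theorem \ref{thm:graph} are Markov random fields, and we show that over a free group no Markov random field can be a counterexample.
\begin{thm}\label{thm:tree}
Every finitely dependent Markov random field over a finitely generated free group is a Bernoulli factor.
\end{thm}

Our method comes from Bowen's proof \cite{Bo11} that all nontrivial Bernoulli shifts over a group containing $\F$ are weakly isomorphic. That proof starts from the Ornstein--Weiss map \cite{OW87}, which records the differences of i.i.d.\ labels along the edges of a Cayley graph, and passes to larger groups by co-induction. Over a free group the Ornstein--Weiss map is onto. When the Cayley graph has cycles, its image is a proper compact subgroup; Popa \cite{Po06} used the Haar measure of this subgroup to obtain Bernoulli factors that are not Bernoulli. We use its other invariant cosets. Each is the image of a Bernoulli shift under a map of finite range, hence finitely dependent. That map is not equivariant, and for suitable cosets no equivariant map can replace it.

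Two further tools are borrowed. The obstruction to equivariance is derived from Popa's cocycle superrigidity theorem \cite{Po07,Po08}. To make it stable under weak limits we adapt the method of locally minimal cochains, due to Kaufman, Kazhdan and Lubotzky \cite{KKL16} and Evra and Kaufman \cite{EK16}; see \cite{DLV24} for finite cube complexes. The closest precedent for this step is the work of Gohla and Thom \cite{GT24}, who use high-dimensional expansion of buildings and second cohomology to obstruct weak containment between actions of $p$-adic lattices.

\section{Reduction to subgroups by co-induction}\label{sec:coinduction}

This section shows that examples pass from a subgroup to the whole group. Fix a subgroup $H<G$.

\begin{defn}
Let $\mu$ be a process over $H$. The {\em co-induced process} $\tilde\mu$ is the measure on $A^G$ under which the restrictions of $x$ to the left cosets of $H$ are independent and, for each $g\in G$, the function $h\mapsto x(gh)$ on $H$ has law $\mu$. Since $\mu$ is $H$-invariant, the last condition depends only on the coset $gH$. So $\tilde\mu$ is well-defined and $G$-invariant.
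\end{defn}

\begin{lem}\label{lem:coinduce}
If $\mu$ is finitely dependent then so is $\tilde\mu$. If $\tilde\mu$ is a Bernoulli factor, or a weak limit of Bernoulli factors, then the same is true of $\mu$.
\end{lem}
\begin{proof}
Let $D\subset H$ witness the finite dependence of $\mu$ and let $U,V\subset G$ satisfy $UD\cap VD=\emptyset$. For each coset $gH$, the restrictions of $x$ to $U\cap gH$ and $V\cap gH$ are independent. Different cosets are independent, so $x|_U$ and $x|_V$ are independent.

The restriction map $A^G\to A^H$ is continuous and $H$-equivariant, and it sends $\tilde\mu$ to $\mu$. Splitting $G$ into right cosets identifies $\Omega_G$, as an $H$-space, with $([0,1]^{H\backslash G})^H\cong\Omega_H$. Thus restriction sends Bernoulli factors over $G$ to Bernoulli factors over $H$. The second statement follows.
\end{proof}

\section{Twisting the Ornstein--Weiss map}\label{sec:twist}

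The goal of this section is theorem \ref{thm:main}. Let $H$ be a group with identity $e$ and a finite generating set $S$. Write $H=F/R$, where $F$ is free on $S$. The Cayley graph has a directed edge $(g,s)$ from $g$ to $gs$ for each $g\in H$ and $s\in S$. Let $K$ be a finite subgroup of the circle group $\T$, written multiplicatively.

\begin{defn}
A {\em connection} is a function $x:H\times S\to K$, regarded as a point of $(K^S)^H$. For $g\in H$ and $w\in F$, let $x(g,w)$ be the product of the labels along the path that starts at $g$ and spells $w$, with a label inverted when its edge is crossed backwards. The numbers $x(g,w)$ with $w\in R$ are the {\em holonomies} of $x$.

The connection is {\em homogeneous} if $x(g,w)$ is independent of $g$ for every $w\in R$. It is {\em twisted} if $x(e,w)\ne1$ for some $w\in R\cap[F,F]$.
\end{defn}

The Ornstein--Weiss map is the equivariant homomorphism
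$$\phi:K^H\to(K^S)^H,\qquad \phi(y)(g,s)=y(g)^{-1}y(gs).$$
Its image consists of the connections whose holonomies are all $1$. Indeed, for such a connection $x$ we can define $y(g)=x(e,w)$, where $w$ is any word representing $g$, and then $x=\phi(y)$. So for any connection $x_0$, the coset
$$X(x_0)=x_0\cdot\phi(K^H)$$
is the set of connections having the same holonomies as $x_0$. Let $\mu_{x_0}$ be the law of $x_0\cdot\phi(y)$, where the $y(g)$ are independent and uniform in $K$.

\begin{lem}\label{lem:dependent}
If $x_0$ is homogeneous then $\mu_{x_0}$ is a finitely dependent process over $H$.
\end{lem}
\begin{proof}
The translates of $x_0$ have the same holonomies as $x_0$, so $X(x_0)$ is $H$-invariant. The measure $\mu_{x_0}$ is the only probability measure on $X(x_0)$ that is invariant under multiplication by the compact group $\phi(K^H)$. This group is $H$-invariant, so every translate of $\mu_{x_0}$ has the same property. Hence $\mu_{x_0}$ is $H$-invariant.

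Let $D=S\cup\{e\}$. The restriction of $x_0\cdot\phi(y)$ to $U$ is a function of $y|_{UD}$, which gives finite dependence.
\end{proof}

We will use the following case of cocycle superrigidity.
\begin{thm}[Popa \cite{Po07,Po08}]\label{thm:popa}
Suppose that $H$ is an infinite group with property (T), or the direct product of a nonamenable group and an infinite group. Let $Y$ be a Bernoulli shift over $H$ and let $c:H\times Y\to\T$ be measurable, with $c(gh,y)=c(g,hy)c(h,y)$ almost everywhere. Then there are a homomorphism $\chi:H\to\T$ and a measurable $u:Y\to\T$ such that $c(g,y)=\chi(g)u(gy)/u(y)$ almost everywhere.
\end{thm}

The separation of variables in the next proof is a variant of a step in Popa's own argument; see also \cite{Fu07}.

\begin{prop}\label{prop:nofactor}
Let $H$ be as in theorem \ref{thm:popa} and let $x_0$ be a twisted homogeneous connection. Then there is no measurable equivariant map $\Omega_H\to X(x_0)$, even one defined only almost everywhere.
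\end{prop}
\begin{proof}
Suppose $\xi$ is such a map. For $\omega,\omega'\in\Omega_H$, all holonomies of $\xi(\omega)/\xi(\omega')$ equal $1$. So we may define
$$c\big(g,(\omega,\omega')\big)=\frac{\xi(\omega)(e,w)}{\xi(\omega')(e,w)},$$
where $w$ is any word representing $g^{-1}$. A path from $e$ to $(gh)^{-1}$ can be taken through $h^{-1}$, and $\xi(\omega)(h^{-1},w)=\xi(h\omega)(e,w)$ by equivariance. Therefore $c$ is a cocycle over $\Omega_H\times\Omega_H$, which is a Bernoulli shift.

Put $\xi_s(\omega)=\xi(\omega)(e,s)$. Theorem \ref{thm:popa} gives $\chi$ and $u$ such that, for $s\in S$,
\begin{equation}\label{eqn:split}
\frac{\xi_s(\omega)}{\xi_s(\omega')}=\chi(s)^{-1}\,\frac{u(s^{-1}\omega,s^{-1}\omega')}{u(\omega,\omega')}.
\end{equation}
Consider the function
$$p(\omega,\omega',\omega'')=\frac{u(\omega,\omega')\,u(\omega',\omega'')}{u(\omega,\omega'')}.$$
By (\ref{eqn:split}), $p\circ s^{-1}=\chi(s)p$ for all $s\in S$. The action on $\Omega_H^3$ is mixing, so $p$ is constant and $\chi=1$. Fix a typical $\omega''$ and set $v(\omega)=u(\omega,\omega'')$. Then $u(\omega,\omega')=p\,v(\omega)/v(\omega')$ almost everywhere.

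Now (\ref{eqn:split}) says that the function $\xi_s(\omega)v(\omega)/v(s^{-1}\omega)$ takes the same value at almost every pair of points. So it is a constant $\rho(s)$, and by equivariance
$$\xi(\omega)(g,s)=\rho(s)\,\frac{v\big((gs)^{-1}\omega\big)}{v(g^{-1}\omega)}.$$
Extend $\rho$ to a homomorphism $F\to\T$. Along a closed path the factors involving $v$ cancel. Thus $x_0(e,w)=\xi(\omega)(e,w)=\rho(w)$ for all $w\in R$. Since $\rho$ is trivial on $[F,F]$, the connection $x_0$ is not twisted. This is a contradiction.
\end{proof}

It remains to find twisted homogeneous connections. Call $\Gamma$ a {\em tree group} if it is a free group of finite rank or a free product of finitely many (at least two) groups of order 2. With the standard generators its undirected Cayley graph is a regular tree, and every $T_d$ arises in this way. If $H$ is a product of tree groups and $P$ is the corresponding product of trees, then a signing of $P$ defines a connection: $x(g,s)$ is the sign of the edge $\{g,gs\}$.

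\begin{lem}\label{lem:frustrated}
Let $H$ be a product of $k\ge2$ tree groups. Then $P$ has a fully frustrated signing $x_0$. It is a twisted homogeneous connection, and $X(x_0)$, with $K=\{\pm1\}$, is the set of all fully frustrated signings.
\end{lem}
\begin{proof}
Give an edge in direction $i$ at the vertex $(g_1,\ldots,g_k)$ the sign $(-1)^{|g_1|+\cdots+|g_{i-1}|}$, where $|\cdot|$ is word length. In a square with directions $i<j$, the two edges in direction $i$ have equal signs and the two in direction $j$ have opposite signs. So this signing $x_0$ is fully frustrated.

Filling in the squares makes $P$ simply connected. Hence all fully frustrated signings have the same holonomies, and they lie in $X(x_0)$. Conversely, multiplication by $\phi(y)$ preserves the set of fully frustrated signings. The translates of $x_0$ are fully frustrated, so $x_0$ is homogeneous. The commutator of two generators from different factors spells the boundary of a square, so $x_0$ is twisted.
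\end{proof}

The measure $\mu_{x_0}$ given by this lemma is what we mean by the uniformly random fully frustrated signing.

\begin{lem}\label{lem:hopf}
If $H$ is finitely presented and $H_2(H,\Z)\ne0$ then $H$ has a twisted homogeneous connection for some finite $K<\T$.
\end{lem}
\begin{proof}
The abelian group $R/[F,R]$ is finitely generated. By Hopf's formula, its subgroup $(R\cap[F,F])/[F,R]$ is isomorphic to $H_2(H,\Z)$. So for some finite $K<\T$ there is a homomorphism $\theta:R\to K$ that is trivial on $[F,R]$ and nontrivial on $R\cap[F,F]$.

The fundamental group of the Cayley graph is $R$. Label the edges of a spanning tree by $1$, and label each remaining edge by the value of $\theta$ on its fundamental loop. The resulting connection satisfies $x_0(e,w)=\theta(w)$ for $w\in R$, so it is twisted. If $t\in F$ represents $g$ then $x_0(g,w)=\theta(twt^{-1})=\theta(w)$, so it is homogeneous.
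\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $H$ be the given subgroup. In the second case we may assume that $\Lambda$ is finitely generated, because every nonamenable group has a finitely generated nonamenable subgroup. In all three cases theorem \ref{thm:popa} applies to $H$.

In the first case lemma \ref{lem:frustrated} provides a twisted homogeneous connection $x_0$, and in the third case lemma \ref{lem:hopf} does. In the second case, label the edges in the direction of $\Lambda$ by $1$ and label the other edges by pulling back a fully frustrated signing of $\Z^2$. The holonomy of a closed path equals that of its projection to $\Z^2$, so this connection is also twisted and homogeneous.

By lemma \ref{lem:dependent} and proposition \ref{prop:nofactor}, $\mu_{x_0}$ is finitely dependent and is not a Bernoulli factor. By lemma \ref{lem:coinduce}, the co-induced process over $G$ has both properties as well.
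\end{proof}

\section{Weak limits}\label{sec:limits}

We turn to theorems \ref{thm:limit} and \ref{thm:graph}. The idea is that, on a product of three trees, an equivariant signing with few unfrustrated squares can be corrected equivariantly to one with none. Fix the constants
$$\alpha=\lambda=10^{-6},\qquad \beta=10^{-2},\qquad d\ge4\cdot10^{12}.$$
Let $\Gamma$ be a tree group with Cayley graph $T_d$, and let $\Sigma\subset\Gamma$ be the set of $d$ neighbors of the identity. Let $H=\Gamma^3$ act on the cube complex $P=T_d^3$, and write $o$ for the identity vertex. An {\em equivariant set} of cells is a measurable equivariant map from $\Omega_H$ to the sets of cells of $P$. We usually suppress the argument $\omega$.

\begin{defn}
For a set of edges $\zeta$, let $\delta\zeta$ be the set of squares with an odd number of sides in $\zeta$. A set of squares $\sigma$ is {\em closed} if every cube has an even number of faces in $\sigma$. Note that $\delta\zeta$ is always closed. For a vertex $v$ and an edge $\ell$, put
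$$a(v)=d^{-2}\,\#\{f\in\sigma: v\in f\},\qquad b(\ell)=d^{-1}\,\#\{f\in\sigma:\ell\subset f\}.$$
Say $\sigma$ is {\em minimal at $v$} if $a(v)$ cannot be decreased by replacing $\sigma$ with $\sigma\triangle\delta\zeta$, where $\zeta$ is a set of edges at $v$. It is {\em locally minimal} if it is minimal at every vertex. The {\em density} of an equivariant set of squares is $m(\sigma)=\E[a(o)]$.
\end{defn}

\begin{lem}\label{lem:minimize}
For every equivariant set of squares $\sigma$ there is an equivariant set of edges $\zeta$ such that $\sigma\triangle\delta\zeta$ is almost surely locally minimal and $m(\sigma\triangle\delta\zeta)\le m(\sigma)$.
\end{lem}
\begin{proof}
A Borel graph of bounded degree has a proper Borel coloring with finitely many colors \cite{KST99}. Since $H$ acts essentially freely on $\Omega_H$, we can therefore color the vertices of $P$ equivariantly, with finitely many colors, so that no square has two corners of the same color.

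Cycle through the colors forever. At each step, every vertex $v$ of the current color at which the current set is not minimal {\em acts}: it adds $\delta\zeta_v$ modulo 2, where $\zeta_v$ is the first set of edges at $v$ that decreases $a(v)$. Here the sets of edges at $v$ are ordered by translating a fixed order at $o$.

Vertices that act at the same step change disjoint sets of squares, and each removes more squares than it adds. By invariance (the mass transport principle), a step decreases $d^2m$ by at least $4\P(o\textrm{ acts at this step})$. So these probabilities are summable, and almost surely every vertex acts only finitely often. The procedure therefore converges. Its limit is locally minimal because every vertex has infinitely many turns. Let $\zeta$ be the set of edges used an odd number of times. The bound on the density follows from bounded convergence.
\end{proof}

\begin{lem}\label{lem:link}
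Let $\sigma$ be locally minimal.
\begin{enumerate}
\item Among the cubes containing a vertex $v$, a proportion at least $a(v)/7$ have an odd number of their three faces at $v$ in $\sigma$.
\item Among the cubes containing an edge $\ell$, a proportion at least $b(\ell)/2$ have exactly one of their two faces at $\ell$ in $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x,y,z$ range over the edges at $v$ in the three directions. Write $\sigma(x,y)\in\Z/2\Z$ for the indicator that the square spanned by $x$ and $y$ is in $\sigma$, and put
$$\kappa(x,y,z)=\sigma(x,y)+\sigma(x,z)+\sigma(y,z).$$
Let $q$ be the proportion of triples with $\kappa=1$. Choose $x_0,y_0,z_0$ independently and uniformly, and define a set of edges at $v$ by
$$\zeta(x)=\sigma(x,z_0),\qquad \zeta(y)=\sigma(y,z_0),\qquad \zeta(z)=\sigma(x_0,z)+\sigma(x_0,z_0).$$
Then $\sigma'=\sigma\triangle\delta\zeta$ satisfies
\begin{align*}
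\sigma'(x,y)&=\kappa(x,y,z_0),\\
\sigma'(y,z)&=\kappa(x_0,y,z)+\kappa(x_0,y,z_0),\\
\sigma'(x,z)&=\kappa(x,y_0,z)+\kappa(x,y_0,z_0)+\kappa(x_0,y_0,z)+\kappa(x_0,y_0,z_0).
\end{align*}
So the expected value of $a(v)$ for $\sigma'$ is at most $7q$. By minimality $a(v)\le7q$.

The squares containing $\ell$ fall into two families of size $d$, according to their direction. Let $b_1,b_2$ be the proportions of these families that lie in $\sigma$, so that $b:=b(\ell)=b_1+b_2$. Minimality, applied to $\zeta=\{\ell\}$, gives $b\le1$. The proportion in the second statement is $b-2b_1b_2\ge b-b^2/2\ge b/2$.
\end{proof}

From now on $\sigma$ is an equivariant set of squares with density $m$. Choose $s_1,s_2,s_3\in\Sigma$ uniformly, independently of each other and of $\omega$. Let $Q$ be the cube with corners $(s_1^i,s_2^j,s_3^k)$, where $i,j,k\in\{0,1\}$. When we speak of a given cell of $Q$, we mean the cell in a given position in this parametrization.

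Translation by $t^{-1}$, where $t=(s_1,e,e)$, carries $Q$ to the cube determined by $(s_1^{-1},s_2,s_3)$ and reverses the first parameter. Moreover $(s_1,\omega)\mapsto(s_1^{-1},t^{-1}\omega)$ preserves the measure. The same holds in the other two directions. So, when computing with equivariant sets, we may reflect $Q$ and assume that any given corner is $o$.

The probabilities that the three faces of $Q$ at $o$ lie in $\sigma$ add up to $m$. Consequently, for a given corner $v$, edge $\ell$ and face $f$ of $Q$,
\begin{equation}\label{eqn:means}
\E[a(v)]=m,\qquad \E[b(\ell)]\le m,\qquad \P(f\in\sigma)\le m.
\end{equation}
Also, any fixed square of $P$ lies in $\sigma$ with probability at most $d^2m$.

\begin{lem}\label{lem:mixing}
Suppose $m\le\lambda^2/d^2$. Let $\mathcal A$ be an equivariant set of cells, let $f$ be a given face of $Q$ and let $C$ be a given cell of $Q$ disjoint from $f$. Then
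$$\P(C\in\mathcal A,\ f\in\sigma)\le2\lambda\sqrt{m\,\P(C\in\mathcal A)}.$$
\end{lem}
\begin{proof}
The cell $C$ is contained in the face $f_0$ opposite to $f$. We may assume that $f_0$ is the face at $o$ determined by $s_1$ and $s_2$, so that $f=(e,e,s_3)f_0$. Condition on $s_1,s_2$, and let $p,q\in L^2(\Omega_H)$ be the indicators of the events $C\in\mathcal A$ and $f_0\in\sigma$. The conditional probability to be estimated is $\langle p,Mq\rangle$, where
$$Mq(\omega)=\frac1d\sum_{s\in\Sigma}q\big((e,e,s)^{-1}\omega\big).$$
The third copy of $\Gamma$ acts on $\Omega_H$ as a Bernoulli shift. So its representation on the functions of mean zero is contained in a multiple of the regular representation. By Kesten's theorem \cite{Ke59}, the norm of $M$ on these functions is at most $2\sqrt{d-1}/d\le\lambda$. Since $\E q\le d^2m\le\lambda^2$,
$$\langle p,Mq\rangle\le\E p\,\E q+\lambda\sqrt{\E p\,\E q}\le2\lambda\sqrt{\E p\,\E q}.$$
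Now average over $s_1,s_2$, using the Cauchy--Schwarz inequality and (\ref{eqn:means}).
\end{proof}

\begin{prop}\label{prop:empty}
If $\sigma$ is almost surely closed and locally minimal, and $m\le\lambda^2/d^2$, then $\sigma$ is almost surely empty.
\end{prop}
\begin{proof}
Call a vertex $v$ {\em heavy} if $a(v)>\alpha$. Call an edge $\ell$ {\em critical} if $b(\ell)>\beta$ and neither endpoint is heavy. By (\ref{eqn:means}), a given corner of $Q$ is heavy with probability at most $m/\alpha$, and a given edge is critical with probability at most $m/\beta$.

Let $v$ be a given corner. If an odd number of the faces of $Q$ at $v$ lie in $\sigma$ then, as $\sigma$ is closed, so does one of the three faces disjoint from $v$. By lemmas \ref{lem:link} and \ref{lem:mixing},
\begin{equation}\label{eqn:heavy}
\E\big[a(v)1_{v\textrm{ heavy}}\big]\le7\cdot3\cdot\frac{2\lambda m}{\sqrt\alpha}=0.042\,m.
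\end{equation}

Let $\ell$ be a given edge. If exactly one of the faces of $Q$ at $\ell$ lies in $\sigma$, then so does one of the other four faces. Two of these four are disjoint from $\ell$, and lemma \ref{lem:mixing} applies to them. Each of the remaining two is perpendicular to $\ell$ at an endpoint, which we may take to be $o$. Conditionally on $\omega$ and $\ell$, such a face is uniform among the $d^2$ squares at $o$ perpendicular to $\ell$. So if $\ell$ is critical, it lies in $\sigma$ with conditional probability at most $\alpha$. By lemma \ref{lem:link},
\begin{equation}\label{eqn:critical}
\E\big[b(\ell)1_{\ell\textrm{ critical}}\big]\le2\Big(2\cdot\frac{2\lambda m}{\sqrt\beta}+2\cdot\frac{\alpha m}{\beta}\Big)\le0.001\,m.
\end{equation}

Finally, let $f$ be a given face. If $f\in\sigma$ then some other face of $Q$ is in $\sigma$, so at least one of the following occurs.
\begin{enumerate}
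\item One of the four corners of $f$ is heavy.
\item One of the four sides of $f$ is critical.
\item Some side $\ell$ of $f$ has $b(\ell)\le\beta$, and the other face of $Q$ at $\ell$ is in $\sigma$.
\item The face opposite to $f$ is in $\sigma$.
\end{enumerate}
For a corner $v$ of $f$, the probability that $v$ is heavy and $f\in\sigma$ is at most the left side of (\ref{eqn:heavy}). For a side $\ell$, the probability that $\ell$ is critical and $f\in\sigma$ is at most the left side of (\ref{eqn:critical}). In the third case we may assume $o\in\ell$. Conditionally on $\omega$ and $f$, the other face at $\ell$ is then in $\sigma$ with probability at most $b(\ell)\le\beta$. In the fourth case lemma \ref{lem:mixing} applies with $\mathcal A=\sigma$. Altogether,
$$\P(f\in\sigma)\le(4\cdot0.042+4\cdot0.001+4\beta+2\lambda)\,m\le m/4.$$
Summing over the three faces at $o$ gives $m\le3m/4$. Hence $m=0$.
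\end{proof}

\begin{prop}\label{prop:gap}
Let $\xi$ be a measurable $H$-equivariant map from $\Omega_H$ to the signings of $P$. Then the set of unfrustrated squares of $\xi$ has density greater than $\lambda^2/d^2$. In particular, the laws of such maps cannot converge to a measure on fully frustrated signings.
\end{prop}
\begin{proof}
The frustrated squares form the set $\delta\eta$, where $\eta$ is the set of negative edges. A cube has six faces, so the complementary set $\sigma$ of unfrustrated squares is closed.

Suppose $m(\sigma)\le\lambda^2/d^2$ and let $\zeta$ be given by lemma \ref{lem:minimize}. Then $\sigma\triangle\delta\zeta$ is empty by proposition \ref{prop:empty}. So reversing the signs of $\xi$ on $\zeta$ produces an equivariant fully frustrated signing. This is impossible by lemma \ref{lem:frustrated} and proposition \ref{prop:nofactor}. The last statement follows because the density of unfrustrated squares is a continuous function of the law of the signing.
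\end{proof}

\begin{proof}[Proof of theorem \ref{thm:limit}]
Take $d$ even and let $\Gamma$ be free of rank $d/2$. It embeds in $\F$, so $H=\Gamma^3$ embeds in $G$. Connections over $H$ with values in $\{\pm1\}$ are the same as signings of $P$. By lemmas \ref{lem:dependent} and \ref{lem:frustrated}, the uniformly random fully frustrated signing is a finitely dependent process over $H$. By proposition \ref{prop:gap} it is not a weak limit of Bernoulli factors. Now apply lemma \ref{lem:coinduce}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:graph}]
The random signing is $x_0\cdot\phi(y)$, and the sign of an edge depends only on the values of $y$ at its endpoints. This gives the independence statement. The squares of $P$ are its $4$-cycles, so $\mathrm{Aut}(P)$ preserves the set of fully frustrated signings. It also preserves the image of $\phi$, and invariance follows as in lemma \ref{lem:dependent}.

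Let $\Gamma$ be a tree group with Cayley graph $T_d$. A factor of i.i.d.\ on $T_d\times\Z$ or $T_d^3$ is in particular an $H$-equivariant function on $\Omega_H$, where $H=\Gamma\times\Z$ or $H=\Gamma^3$. So the remaining statements follow from lemma \ref{lem:frustrated} and propositions \ref{prop:nofactor} and \ref{prop:gap}.
\end{proof}

\section{Markov random fields over free groups}\label{sec:tree}

This last section is devoted to theorem \ref{thm:tree}.

\begin{defn}
A process over a finitely generated group is a {\em Markov random field} if there is a number $k$ with the following property. For every finite set $U$, the conditional law of $x|_U$ given all other coordinates depends only on those within distance $k$ of $U$.
\end{defn}

For example, conditionally on the signs outside a finite set of edges, the signing of theorem \ref{thm:graph} is uniform among the fully frustrated completions. So it is a Markov random field.

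The proof below uses co-induction along a growing sequence of random forests. Each component of the forest plays the role of a coset and carries its own independent copy of the process.

\begin{proof}[Proof of theorem \ref{thm:tree}]
Let $\mu$ be the process and let $T$ be the Cayley tree of the free group $G$. Choose $k\ge1$ as in the definition, and so large that sets at distance greater than $k$ are independent. Split each label of $\Omega_G$ into countably many independent labels. Using the first of these and \cite{KST99}, color the edges of $T$ equivariantly with colors $1,\ldots,N$ so that distinct edges of the same color are at distance greater than $3k$. Let $F_j$ be the spanning forest formed by the edges of color at most $j$.

For $j=0,\ldots,N$ we will equivariantly assign a configuration $x_C\in A^G$ to each component $C$ of $F_j$. Conditionally on the coloring, these configurations will be independent with law $\mu$. Since $F_N=T$, this proves the theorem. The components of $F_0$ are single vertices. To begin, each vertex $g$ uses a fresh label to sample a configuration $z_g$ with law $\mu$, and we set $x_{\{g\}}=gz_g$.

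Let $j\ge1$, let $C$ be a component of $F_j$, and let $L$ be the set of its edges of color $j$. Deleting $L$ from the whole tree $T$ leaves a collection of subtrees. Each contains exactly one of the components $C'\subset C$ of $F_{j-1}$, and we denote it by $T(C')$. Define $z\in A^G$ to agree with $x_{C'}$ on $T(C')$ for every $C'$.

For $\ell\in L$ let $U_\ell$ be the set of vertices within distance $k$ of an endpoint of $\ell$, and let $U=\bigcup_{\ell\in L}U_\ell$. The sets $T(C')\setminus U$ are pairwise at distance greater than $k$, so under $\mu$ they are jointly independent. Therefore the restriction of $z$ to $G\setminus U$ has the same law as it would under $\mu$.

The finite sets $U_\ell$ are also pairwise at distance greater than $k$. By the Markov property, under $\mu$ they are conditionally independent given the coordinates outside $U$, and the conditional law on each $U_\ell$ depends only on the coordinates outside $U$ that lie within distance $k$ of it. Resample $z$ on each $U_\ell$ according to this law, using a fresh label attached to $\ell$. Call the result $x_C$. It has law $\mu$.

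The group acts freely on the edges of $T$, so the resampling rules can be chosen equivariantly. Different components of $F_j$ use different components of $F_{j-1}$ and different fresh labels, so their configurations are independent. This completes the induction.
\end{proof}

\end{document}
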